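\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.4cm]{geometry}
\DeclareMathOperator{\RRe}{Re}
\DeclareMathOperator{\IIm}{Im}
\DeclareMathOperator{\arsinh}{arsinh}
\newcommand{\vep}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\EE}{\mathbf E}
\newcommand{\AV}{\mathbf A}
\newcommand{\XX}{\mathbf X}
\newcommand{\sect}[1]{\begin{center}\textbf{\S #1}\end{center}}
\newcommand{\hd}[1]{\medskip\textsc{#1.}}
\begin{document}

\begin{center}
\textbf{Selberg's Formulas for Gram's Law:\\ Shorter Intervals and Moments of High Order}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\textbf{Annotation.} Let $\Delta_n$ be the displacement of the $n$th
zero of the Riemann zeta function from the $n$th Gram interval. We prove
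Selberg's formulas for the $k$th moments of $\Delta_n$, $N<n\le N+M$, for all
$N^{3/10+\vep}\le M\le N$ and uniformly for $k=o(\ln\ln N)$. Korolev's theorem
requires $M\ge N^{27/82+\vep}$ and is asymptotic only for $k\ll\ln\ln\ln N$.
No unproved hypothesis is used.}

\sect{1. Introduction}

Let $\vartheta(t)$ be the continuous branch of the argument of
$\pi^{-s/2}\Gamma(s/2)$, $s=\frac12+it$, that vanishes at $t=0$, and let
$S(t)=\pi^{-1}\arg\zeta(\frac12+it)$. Write $0<\gamma_1\le\gamma_2\le\ldots$ for
the ordinates of all the zeros of $\zeta(s)$ in the upper half-plane, with
multiplicities. Their counting function satisfies
\begin{equation}\label{RvM}
N(t+0)=\pi^{-1}\vartheta(t)+1+S(t+0),\qquad S(t)\ll\ln t .
\end{equation}
The Gram point $t_n>7$ is given by $\vartheta(t_n)=(n-1)\pi$. If
$t_{m-1}<\gamma_n\le t_m$, we put $\Delta_n=m-n$.

Gram's computations of 1903 showed that $\Delta_n=0$ for the first fifteen
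zeros. This behavior is not typical. In 1946 Selberg \cite{Sb} announced
formulas for the moments of $\Delta_n$, $n\le N$, which show that $\Delta_n$ is
asymptotically normal with variance $L/(2\pi^2)$, where $L=\ln\ln N$. Proofs were
published by Korolev \cite{K1,K2,K3}; see also his survey \cite{K4}. His results
hold on short intervals. By \cite[Theorem 6]{K2}, if $M$ is about
$N^{27/82+\vep}$ and $1\le k\le\sqrt L$, then
\begin{gather*}
\sum_{N<n\le N+M}\Delta_n^{2k}=\frac{(2k)!}{k!}\frac{ML^k}{(2\pi)^{2k}}
\bigl(1+\theta(10A)^{k+1}L^{-1/2}\bigr),\\
\Bigl|\sum_{N<n\le N+M}\Delta_n^{2k-1}\Bigr|\le e^9(Bk)^kML^{k-1},
\end{gather*}
where $|\theta|\le1$, $A=e^{21}\vep^{-3/2}$ and $B=e^{-8}A^2$. The first relation
is an asymptotic formula only when $k\ll\ln L$. The exponent $27/82=0.3292\ldots$
comes from Karatsuba's density theorem (see \cite{KK}), and we know of no smaller
exponent in the literature on these formulas.

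We relax both restrictions. Our main result (Theorem 5) states that, for some
$c=c(\vep)>0$,
\begin{align}
\sum_{N<n\le N+M}\Delta_n^{2k}&=\frac{(2k)!}{k!}\frac{ML^k}{(2\pi)^{2k}}
\Bigl(1+O\Bigl(\sqrt{k/L}\Bigr)\Bigr),\label{even}\\
\sum_{N<n\le N+M}\Delta_n^{2k-1}&\ll\frac{(2k)!}{k!}\frac{ML^{k-1}}{(2\pi)^{2k}},
\label{odd}
\end{align}
uniformly for
\[
N^{3/10+\vep}\le M\le N,\qquad 1\le k\le cL .
\]

A moment of order $2k$ is governed by values about $\sqrt{2k}$ standard
deviations from the mean. On the long interval $[T,2T]$, Radziwi\l\l\ \cite{R}
proved the Gaussian law for $\ln\zeta(\frac12+it)$ up to
$(\ln\ln T)^{1/10-\vep}$ standard deviations. Hagen and Heap \cite{HH} recently
reached $o(\sqrt{\ln\ln T})$ for the upper tail of $\ln|\zeta(\frac12+it)|$.
Beyond that point a correction factor is conjectured, so $k=o(L)$ should be the
whole range in which \eqref{even} is an asymptotic formula. We do not prove
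this optimality. One also expects \eqref{even} for $M=N^{\vep}$. We do not reach
this either: our method stops at $3/10$.

The passage to shorter intervals needs a twisted mean square of $\zeta(s)$ on
intervals of length $T^{3/10+\vep}$. The mean square theorem of Bourgain and Watt
\cite{BW} has the larger exponent $1515/4816$, so we prove what is needed here.
We follow the scheme of Bombieri--Iwaniec \cite{BI} and Iwaniec--Mozzochi
\cite{IM}: a Farey dissection, and then two spacing problems. The second spacing
problem is treated as a count of tangencies between curves. That count adapts the
subcritical multislicing idea of B\'enard and He \cite{BH} (see also
\cite{BH2,Lin}) and combines it with the broad--narrow induction of Bourgain and
Guth \cite{BG}. For the high moments we use the truncated exponentials of
Radziwi\l\l\ \cite{R}, Harper \cite{Ha} and Radziwi\l\l--Soundararajan \cite{RS}.

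Auxiliary statements are collected in \S2. Tangencies are counted in \S3
(Theorem 1), and the count is applied to a double exponential sum in \S4
(Theorem 2). The mean values of $\zeta(s)$ are treated in \S5 (Theorem 3). In \S6
we find the Laplace transform of $S(t)$ (Theorem 4) and deduce \eqref{even} and
\eqref{odd}.

Everywhere $0<\vep<10^{-3}$ is fixed, $N$ and $T$ are large, $e(x)=e^{2\pi ix}$,
$\widehat g(\eta)=\int g(v)e(-v\eta)\,dv$, $x_+=\max(x,0)$, and $\|x\|$ is the
distance from $x$ to $\mathbb Z$. Implied constants and the constants $C$, $c$ may
depend on $\vep$. We write $U\lesssim V$ if $U\ll_\eta T^\eta V$ for each
$\eta>0$. A quantity is \emph{negligible} if it is $O(T^{-C})$ with $C$ as large as
we please. A \emph{weight} is a smooth function supported in a fixed compact set,
each derivative of which is $O(1)$. Other notation is local to the section in
which it appears, unless stated otherwise.

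\sect{2. Auxiliary lemmas}

\textsc{Lemma 1.} \emph{Let $2\le y\le t^2$ and $\sigma_1=\frac12+4/\ln y$. Suppose
that no zero $\beta+i\gamma$ of $\zeta(s)$ satisfies both
$\beta-\frac12>2/\ln y$ and $|t-\gamma|\le y^{3(\beta-1/2)}/\ln y$. Then
\[
S(t)=-\frac1\pi\sum_{2\le n<y^3}\frac{\Lambda_y(n)\sin(t\ln n)}{n^{\sigma_1}\ln n}
+O\Bigl(\frac1{\ln y}\Bigl|\sum_{n<y^3}\frac{\Lambda_y(n)}{n^{\sigma_1+it}}\Bigr|
+\frac{\ln t}{\ln y}\Bigr).
\]
The coefficients do not depend on $t$; they satisfy $0\le\Lambda_y(n)\le\Lambda(n)$,
and $\Lambda_y(n)=\Lambda(n)$ for $n\le y$.}

\smallskip This is a special case of \cite[Theorem 2]{Sa}.

\hd{Lemma 2} \emph{Let $n$ run over an interval of length at most $B$, $B\ge1$.
The sum $\sum e(f(n))$ is $\ll B\lambda^{1/2}+\lambda^{-1/2}$ if
$|f''|\asymp\lambda$, and is $\ll B\lambda^{1/6}+B^{1/2}\lambda^{-1/6}$ if
$|f'''|\asymp\lambda$. Also, $(\frac{13}{84}+\eta,\frac{55}{84}+\eta)$ is an
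exponent pair for every small $\eta>0$.}

\smallskip See \cite[Theorems 5.9, 5.11]{T} and \cite{B}.

\hd{Lemma 3} \emph{Let $w(x,y)$ be a weight on $(0,\infty)\times(0,\infty)^2$, let
$f$ be real with all derivatives $O(1)$ on a box containing its support, and put
$I(y)=\int w(x,y)e(Zf(x,y))\,dx$, $Z\ge1$. Let $C$ be arbitrary. If $|f_x|\gg1$,
then $I(y)\ll Z^{-C}$. If $f_{xx}\gg1$ and $f_x(x(y),y)=0$, then
\[
I(y)=Z^{-1/2}w_1(y)\,e\bigl(Zf(x(y),y)\bigr)+O(Z^{-C})
\]
with a weight $w_1$.}

\smallskip See \cite[Main Theorem and Lemma 3.1]{KPY}.

\hd{Lemma 4} \emph{Take $d+1$ families of infinite cylinders of radius $O(1)$ in
$\mathbb R^{d+1}$, each with at most $m$ members. Suppose that the unit directions
of any $d+1$ cylinders, one from each family, have determinant at least $\nu$ in
modulus. Then the set of points covered by every family has volume
$\ll_\nu m^{(d+1)/d}$.}

\smallskip This follows from Guth's endpoint form \cite{G} of the multilinear
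Kakeya theorem of Bennett, Carbery and Tao.

\hd{Lemma 5} \emph{Let $1\le Z\le W\le T$ and let $\kappa$ be a weight on
$(0,\infty)$. Let $a_m,b_m\ll1$ be supported on an interval of length $O(W)$. Then
\[
\int_0^1\!\!\int_0^1\Bigl|\sum_{m,l}\kappa\Bigl(\frac{m-l}Z\Bigr)a_m\overline b_l\,
e\bigl(\theta_1(m-l)+\theta_2(m^2-l^2)\bigr)\Bigr|^3d\theta_1\,d\theta_2
\lesssim ZW^2 .
\]}

\textsc{Proof.} By polarization we may take $a=b$. Let $Z_1\asymp Z$ be an integer
with $\kappa(y/Z)=0$ for $y\ge Z_1/2$, and put
\[
G=\sum_{m\ne l}\Bigl(1-\frac{|m-l|}{Z_1}\Bigr)_+a_m\overline a_l\,
e\bigl(\theta_1(m-l)+\theta_2(m^2-l^2)\bigr).
\]
Our sum is the convolution in $\theta_1$ of $G$ with a kernel of bounded
$L^1$-norm, so it suffices to treat $G$. Fej\'er's kernel is non-negative, whence
$G\ge-\sum|a_m|^2\ge-CW$. Therefore $|G|^3\le G^3+2CWG^2$.

The frequencies of $G$ are the distinct vectors $(y,yv)$, where $y=m-l\ne0$ and
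$v=m+l$. Hence $\iint G^2\ll ZW$. Further, $\iint G^3$ is at most a constant times
the number of solutions of
\[
y_1+y_2+y_3=0,\qquad y_1(v_1-v_3)+y_2(v_2-v_3)=0 .
\]
There are $O(Z^2W)$ solutions with $v_1=v_3$. By the divisor bound there are
$\lesssim ZW^2$ others. \hfill$\square$

\sect{3. On tangencies in a family of curves}

Let $d=2$ or $3$. We identify $\mathbb R^{d+1}$ with the space of polynomials of
degree at most $d$. A \emph{cube} is a cell of the standard grid with the
indicated side. For $1\le k\le d$ and $0\le t\le1$, a \emph{$(k,t)$-slab} is a
translate of the set $\{P:|P^{(j)}(t)|\le C,\ 0\le j<k\}$, where $C$ is fixed.

\hd{Lemma 6} \emph{Divide $[0,1]$ into $K_0$ equal intervals $\tau$. Given $n$
unit cubes, one can mark at most $2d$ intervals for each cube so that the
following holds. For every $\tau$ and $t\in\tau$, each $(k,t)$-slab meets
$\ll_{K_0}n^{1-k/(d+1)}$ of the cubes for which $\tau$ is not marked.}

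\hd{Proof} For each $\tau$ separately, begin with all $n$ cubes. While some
$(k,t)$-slab with $t\in\tau$ meets at least $C_1n^{1-k/(d+1)}$ remaining cubes,
select it, mark $\tau$ for those cubes and remove them. At most
$m=n^{k/(d+1)}/C_1$ slabs are selected for each $\tau$.

A cube with more than $2d$ marks has $d+1$ pairwise non-adjacent marked intervals.
We claim that a given set of such intervals is marked for
$\ll_{K_0}m^{(d+1)/k}$ cubes. For $k=1$, any $d+1$ slabs from these intervals meet
$O_{K_0}(1)$ common cubes, by Lagrange interpolation. For $k=2$, $d=3$, the same
is true of two slabs, by Hermite interpolation. For $k=d$, a slab lies in a
cylinder with direction $(x-t)^d$; Vandermonde's determinant and Lemma 4 give the
claim.

So, if $C_1=C_1(K_0)$ is large, at most $n/2$ cubes have more than $2d$ marks.
Erase their marks and repeat the construction for these cubes alone. The bounds
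from successive rounds form a convergent geometric series. \hfill$\square$

\medskip
Let $\cF$ be a finite family of real smooth functions on a closed interval $I_0$
of length $\rho_0$. Repetitions are allowed. Put
\[
\|\psi\|_{z,\rho}=\max_{0\le j\le d}\rho^j|\psi^{(j)}(z)|,\qquad
\cE_d(z;\rho,\delta)=\sum_{\phi\in\cF}
\bigl(\#\{\phi_1\in\cF:\|\phi-\phi_1\|_{z,\rho}\le\delta\}\bigr)^{1/2}.
\]

\textsc{Definition 1.} The family is \emph{$d$-regular} if each difference $\psi$
of two members satisfies
$\rho_0^{d+1}|\psi^{(d+1)}(z)|\ll\|\psi\|_{z,\rho_0}$ on $I_0$.

\medskip
This property passes to subintervals. We record two simple facts. For a finite
family of points $P\in\mathbb R^{d+1}$, let $E(\lambda)$ be the sum, over cubes of
side $\lambda$, of the $\frac32$-th power of the number of points in the cube.
If a set $\Pi$ is covered by $m$ such cubes, then H\"older's and Minkowski's
inequalities give
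\begin{equation}\label{cover}
\sum_P\bigl(\#\{P_1:P_1-P\in\Pi\}\bigr)^{1/2}\ll m^{1/2}E(\lambda).
\end{equation}
For $\Pi=[-\lambda,\lambda]^{d+1}$ the left side is at least $E(\lambda)$. Thus
$\cE_d$ is comparable to a sum of the type $E$, and it changes by a bounded factor
when $\rho$ and $\delta$ do. Next, if the family is divided into parts and each
cube meets at most $m$ parts, then
\begin{equation}\label{split}
E(\lambda)\le m^{1/2}\sum_{\text{parts}}E_{\text{part}}(\lambda).
\end{equation}

\hd{Theorem 1} \emph{Let $\cF$ be $d$-regular with $T^{O(1)}$ members. For
$1\le r\le T$, $\delta>0$ and every $z_0\in I_0$,
\[
\frac1{\rho_0}\int_{I_0}\cE_d\bigl(z;\rho_0/r,\delta r^{-d/2}\bigr)\,dz
\lesssim\cE_d(z_0;\rho_0,\delta).
\]}

\textsc{Proof.} \emph{Step 1: rescaling.} We may suppose that $I_0=[0,1]$,
$\delta=1$ and $r$ is a power of $2$. For a dyadic interval $I=[z_I,z_I+\rho]$ put
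\[
P_I\phi(t)=\rho^{-d/2}\sum_{j=0}^d\phi^{(j)}(z_I)\frac{(\rho t)^j}{j!}.
\]
For $\cG\subset\cF$, let $E_I(\cG,\lambda)$ be the sum $E(\lambda)$ for the points
$P_I\phi$, $\phi\in\cG$. By regularity and Gronwall's inequality,
$|P_I\psi|\asymp\rho^{-d/2}\|\psi\|_{z,\rho}$ for all differences $\psi$ and all
$z\in I$. Let $\mathcal M_I(\cG)$ be the mean of $E_J(\cG,1)$ over dyadic
$J\subset I$ of length $1/r$. We have to show that
$\mathcal M_{I_0}(\cF)\lesssim E_{I_0}(\cF,1)$.

Let $J\subset I$ be dyadic, $|J|=\rho/K$, and put $t=(z_J-z_I)/\rho$. Suppose that
$|P_J\psi|\ll\lambda$. Then $\rho^{j-d/2}\psi^{(j)}(z_J)\ll\lambda K^{j-d/2}$, so
$|P_I\psi|\ll\lambda K^{d/2}$. By regularity,
$\rho^{d+1-d/2}\psi^{(d+1)}\ll\rho\lambda K^{d/2}$ on $I$. If $\rho\le K^{-3}$,
Taylor's formula now gives
\begin{equation}\label{plank}
(P_I\psi)^{(j)}(t)\ll\lambda K^{j-d/2},\qquad 0\le j\le d.
\end{equation}
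We call a translate of the region \eqref{plank} a \emph{plank}. It is covered by
$O(K^2)$ cubes of side $\lambda$. From \eqref{cover} we obtain
\begin{equation}\label{triv}
E_J(\cG,\lambda)\ll K^3E_I(\cG,\lambda)\ \text{ always},\qquad
E_J(\cG,\lambda)\ll KE_I(\cG,\lambda)\ \text{ if }|I|\le K^{-3}.
\end{equation}

\emph{Step 2: one change of scale.} Let $K_0\le K$ be powers of $4$, let
$|I|\le K^{-3}$, and divide $I$ into $K_0$ equal intervals $\tau$. Given $\cG$ and
$\lambda$, we shall mark $O(1)$ intervals for each $\phi\in\cG$ with the following
property. If $\tau$ is not marked for any member of $\cG'\subset\cG$, then
\begin{equation}\label{broad}
E_J(\cG',\lambda)\ll_{K_0}(\ln T)^2\prod_{k=0}^d
E_I\bigl(\cG,\lambda K^{k-d/2}\bigr)^{1/(d+1)}
\end{equation}
for all dyadic $J\subset\tau$ with $|J|=|I|/K$.

Call a cube of side $\lambda K^{k-d/2}$ a $k$-cube. It has \emph{size} $w$, a power
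of $2$, if the number of points $P_I\phi$, $\phi\in\cG$, in it lies in $[w,2w)$.
For each $k\ge1$, each $k$-cube and each $w$, apply Lemma 6 (rescaled, with this
$k$) to the $(k-1)$-cubes of size $w$ inside it. A function $\phi$ receives the
marks of the $d$ cubes that contain $P_I\phi$.

Divide $\cG'$ into $O(\ln^4T)$ classes according to the sizes $w_0,\ldots,w_d$ of
the cubes containing $P_I\phi$. A plank meets $O(1)$ $d$-cubes. At the scale of
the $(k-1)$-cubes it lies in a $(k,t)$-slab. A $k$-cube of size $w_k$ contains at
most $2w_k/w_{k-1}$ $(k-1)$-cubes of size $w_{k-1}$. So the number of points of one
class in a plank is
\[
\ll_{K_0}w_0\prod_{k=1}^d(w_k/w_{k-1})^{1-k/(d+1)}=\prod_{k=0}^dw_k^{1/(d+1)} .
\]
By \eqref{split} and \eqref{plank},
$E_J(\cG',\lambda)\ll_{K_0}(\ln T)^2\sum_{\phi\in\cG}\prod_kw_k(\phi)^{1/(2d+2)}$.
H\"older's inequality gives \eqref{broad}.

\emph{Step 3: induction.} Fix a small $\eta>0$ and define
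\[
\cN_I(\cG)=\max_{a\in\frac12\mathbb Z}K^{-\eta a^2}E_I(\cG,K^a).
\]
We have $E_I(\cG,K^a)\le K^{2a_+}E_I(\cG,1)$. So the maximum is attained with
$0\le a\le2/\eta$, and
$E_I(\cG,1)\le\cN_I(\cG)\le K^{1/\eta}E_I(\cG,1)$.

Apply Step 2 with all $\lambda=K^a$, $0\le a\le2/\eta$. Each $\phi$ receives
$O_\eta(1)$ marks. Let $\cG''_\tau$ consist of the functions for which $\tau$ is
marked, and let $\cG'_\tau=\cG\setminus\cG''_\tau$. The mean of $(a+k-d/2)^2$ over
$0\le k\le d$ is at most $a^2+\frac54$. Hence \eqref{broad} gives
\[
\cN_J(\cG'_\tau)\ll_{K_0}(\ln T)^2K^{5\eta/4}\cN_I(\cG)
\qquad(J\subset\tau,\ |J|=|I|/K).
\]
Each function lies in $O_\eta(1)$ of the families $\cG''_\tau$, so
$\sum_\tau E_I(\cG''_\tau,\lambda)\ll_\eta E_I(\cG,\lambda)$. Using \eqref{triv}
with $K_0$ in place of $K$, we get
\[
K_0^{-1}\sum_\tau\cN_\tau(\cG''_\tau)\ll_\eta\cN_I(\cG),
\]
with a constant that does not depend on $K_0$.

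We prove by induction on $|I|$ that
\begin{equation}\label{ind}
\mathcal M_I(\cG)\le C_2K(r|I|)^{2\eta}\cN_I(\cG)
\qquad(1/r\le|I|\le K^{-3},\ \cG\subset\cF).
\end{equation}
For $r|I|<K$ this follows from \eqref{triv}. Otherwise, on each $\tau$ divide $\cG$
into $\cG'_\tau$ and $\cG''_\tau$ and use \eqref{split}. Apply the induction
hypothesis to $\cG'_\tau$ on the intervals $J$, and to $\cG''_\tau$ on $\tau$. This
gives the right side of \eqref{ind} multiplied by
\[
C(K_0)(\ln T)^2K^{-3\eta/4}+C(\eta)K_0^{-2\eta}.
\]
The factor is less than $1$ if $K_0=K_0(\eta)$ is large and
$K\asymp(\ln T)^{4/\eta}$. Thus \eqref{ind} holds.

Finally, pass from $I_0$ to intervals of length $\max(K^{-3},1/r)$ by the first
bound in \eqref{triv}. We find
$\mathcal M_{I_0}(\cF)\ll K^{10+1/\eta}r^{2\eta}E_{I_0}(\cF,1)$, and $\eta$ was
arbitrary. \hfill$\square$

\sect{4. The estimate of a double exponential sum}

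\textsc{Theorem 2.} \emph{Let $w$ be a weight on $(0,\infty)^2$, let $D\le T$ be a
positive integer, and let $Y=AB\le T^{2/5}$. Then, for all real
$\alpha_1,\alpha_2$,
\[
\Sigma=\sum_{h,k}w\Bigl(\frac hA,\frac kB\Bigr)
e\Bigl(2\sqrt{Thk}+\frac{(hk)^{3/2}}{12D^2\sqrt T}+\alpha_1h+\alpha_2k\Bigr)
\lesssim D\,T^{11/60}Y^{5/12}.
\]}

\textsc{Proof.} \emph{Step 1: reductions.} We may suppose that
$0\le\alpha_1,\alpha_2\le1$ and $1\ll A\le B$. We may also suppose that
$Y\ge T^{3/10}$, since otherwise the bound $\Sigma\ll Y$ suffices. Put $R=B/A$.
The exponent pair of Lemma 2, applied to the sum over $k$, gives
\[
\Sigma\lesssim(TY)^{13/168}Y^{3/4}R^{-1/4}.
\]
(The other terms of the phase change the derivatives of $2\sqrt{Thk}$ by factors
$1+o(1)$.) This suffices when $R\ge T^{7/30}$. Three cases remain. We define $n_0$
in each of them, and also $\mu$ in terms of a parameter $u$ introduced below.
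\begin{center}
\begin{tabular}{|c|c|c|c|}\hline
case & range & $n_0$ & $\mu$\\ \hline
I & $1\le R\le T^{1/8}$ & $T^{1/4}$ & $u^2$\\
II & $T^{1/8}<R\le T^{1/5}$ & $T^{1/3}R^{-2/3}$ & $u$\\
III & $T^{1/5}<R<T^{7/30}$ & $R$ & $RT^{-1/5}$\\ \hline
\end{tabular}
\end{center}
Always $T^{1/5}\le n_0\le T^{1/4}$ and $Q_0=(n_0/R)^{1/2}\ge1$.

\emph{Step 2: the Farey dissection.} Put $\ell=RT^{-3/10}$ and take a weight
$\omega\ge0$ with integral $1$. Let $\Sigma(s)$ be the sum $\Sigma$ with the
additional factor $\omega((k/h-s)/\ell)$. Then
$\Sigma=\ell^{-1}\int\Sigma(s)\,ds$, where $s\asymp R$. Each $s$ lies in an arc
$|s-p/q|\le1/(qQ_0)$ with $(p,q)=1$ and $q\le Q_0$. Here $p/q\asymp R$, because
$RQ_0\ge\sqrt{n_0}$. It is enough to estimate the contribution of the arcs with
\[
\tfrac23Q<q\le Q,\qquad Q=Q_0/u,
\]
where $1\le u\le Q_0$ is a power of $\frac32$. Put
\begin{gather*}
n=RQ^2=n_0u^{-2},\qquad \rho=Q^2\ell=nT^{-3/10},\qquad
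\delta=n^{1/2}T^{-1/5},\\
\Lambda=T^{1/2}n^{-3/2},\qquad Z=A/Q=(Y/n)^{1/2},\qquad W=\Lambda\rho=1/\delta .
\end{gather*}
There are $O(n)$ arcs, and
\begin{equation}\label{par}
1\le Z\le W,\quad u^2\rho\le T^{-1/20},\quad
\delta\rho^{-2}=\Lambda T^{-1/10},\quad\delta\rho^{-3}=\Lambda T^{1/5}/n .
\end{equation}
Only pairs with $qk-ph\ll A/Q_0$ contribute to an arc. So the arcs contribute
trivially $\ll nZ(1+A/Q_0)=\sqrt{nY}+Y/u$. This suffices if $u>T^{1/20}$, and we
assume from now on that $u\le T^{1/20}$.

A \emph{frame} for $p/q$ is a pair of integers $p',q'$ with $p'q-pq'=\pm1$ and
$0\le q'\le Q_0/2$. Each fraction has $\asymp u$ frames. For
$z\in I_0=[-1/u,2/u]$ we have $Q/6\le q+q'z\le2Q$. The values
\[
s(z)=\frac{p+p'z}{q+q'z}=\frac pq\pm\frac z{q(q+q'z)}
\]
cover the arc of $p/q$, and $s(z)\asymp R$, $|s'(z)|\asymp Q^{-2}$. Attach to the
frame the function
\[
\phi(z)=2\sqrt{TP(z)}+\alpha_1(q+q'z)+\alpha_2(p+p'z),\qquad
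P(z)=(q+q'z)(p+p'z).
\]
We treat the two signs separately. Let $\cF_0$ be the family of the $O(nu)$
functions with a fixed sign. It remains to estimate
\begin{equation}\label{target}
\Sigma_u=\frac1{u\rho}\sum_{\phi\in\cF_0}\int_{I_0}|\Sigma(s(z))|\,dz .
\end{equation}
Since $P\asymp n$ and $P'^2-2PP''=1$, differentiation gives
\begin{equation}\label{der}
\phi''=-\frac{\sqrt T}{2P^{3/2}},\qquad
\frac{\phi'''}{\phi''}=-\frac{3q'}{q+q'z}\mp\frac3{2P},\qquad
\phi^{(4)}=\frac{4\phi'''^2}{3\phi''}
+\frac34\phi''\Bigl(\frac{2|\phi''|}{\sqrt T}\Bigr)^{4/3}.
\end{equation}
Also $-\phi''\asymp\Lambda$ and $\phi^{(j)}\ll\Lambda u^{j-2}$ for $j\ge2$.

\emph{Step 3: the second spacing problem.} Let $\cF$ consist of the functions
$\phi(z)+v_0+v_1z$ with $\phi\in\cF_0$ and $v_0,v_1\in\mathbb Z$. In the definition
of $\cE_d$ we now let $\phi$ run over $\cF_0$ and $\phi_1$ over $\cF$. Theorem 1
still applies: use it for the finite family with $|v_0|,|v_1|\le T^3$ and divide by
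$T^6$, noting that at all scales below the $v_i$ of two close functions differ by
$O(T)$. By \eqref{der}, a difference $\psi$ satisfies
$\psi^{(4)}\ll u|\psi'''|+u^2|\psi''|$. So $\cF$ is $3$-regular.

The functions with given $q,q'$ form a \emph{leaf}. For two members of a leaf the
functions $s(z)$ differ by an integer $j$. Since
$\phi''=-\frac12\sqrt T(q+q'z)^{-3}s(z)^{-3/2}$, their difference satisfies
\begin{equation}\label{leaf}
|\psi''|\asymp|j|\Lambda/R,\qquad\psi'''\ll u|j|\Lambda/R .
\end{equation}
So every leaf is $2$-regular. We shall prove that
\begin{equation}\label{second}
\int_{I_0}\cE_3(z;\rho,\delta)\,dz\lesssim n\mu^{1/2}.
\end{equation}

\emph{Case I.} Here $\delta(u\rho)^{-3/2}=u^{1/2}$. By Theorem 1, the integral is
$\lesssim u^{-1}\cE_3(0;1/u,u^{1/2})$. By Cauchy's inequality it is enough to show
that $O(nu^3)$ pairs $\phi\in\cF_0$, $\phi_1\in\cF$ satisfy
$|\psi^{(j)}(0)|\le u^{j+1/2}$ for $0\le j\le3$. When the two frames are given,
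there are $O(u^2)$ choices of $v_0,v_1$. As $\Lambda=T^{1/8}u^3$, the conditions
with $j=2,3$ and \eqref{der} imply
\[
\frac{p_1q_1}{pq}=1+O(T^{-1/8}),\qquad\frac{q'}q-\frac{q_1'}{q_1}\ll n^{-1/2}.
\]
We count these by the classical matrix argument of \cite{BI}. Write
\[
\begin{pmatrix}p_1&p_1'\\q_1&q_1'\end{pmatrix}
=\gamma\begin{pmatrix}p&p'\\q&q'\end{pmatrix},\qquad
\gamma=\begin{pmatrix}a&a'\\c&c'\end{pmatrix}\in SL_2(\mathbb Z).
\]
Each fraction has $O(u)$ frames, so we need the bound $O(n)$ for the number of
pairs $(\gamma,p/q)$. We have $|c|=|q_1q'-q_1'q|\ll n^{1/2}/R$. If $c=0$, then
$a=c'=1$ and $a'\ll RT^{-1/8}\le1$, which gives $O(n)$ pairs.

Let $c\ne0$. From $q_1=cp+c'q$ and $q=aq_1-cp_1$ we get $a,c'\ll|c|R$. Since
$ac'\equiv1\pmod c$, there are $O(|c|R^2)$ matrices with this $c$. In particular,
the matrices with $|c|R\le C$ give $O(n)$ pairs. Fix a matrix with $|c|R>C$, where
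$C$ is large, and put $s=p/q$, $s_1=p_1/q_1$, $t=q_1/q$. Then
\[
t=cs+c',\qquad s_1=\frac ac-\frac1{ct},\qquad
2\ln t+\ln s_1-\ln s\ll T^{-1/8}.
\]
For two admissible values $t,\tilde t\asymp1$, the corresponding values of
$\ln s_1-\ln s$ differ by $O(|t-\tilde t|/(|c|R))$. Hence
$t-\tilde t\ll T^{-1/8}$, and $s$ lies in an interval of length $O(T^{-1/8}/|c|)$.
The number of pairs is therefore
\[
\ll n+\sum_{0<c\ll n^{1/2}/R}cR^2\bigl(1+Q^2T^{-1/8}/c\bigr)
\ll n+n^{3/2}T^{-1/8}\ll n .
\]

\emph{Case II.} Put $\rho_1=nT^{-1/6}R^{-2/3}$ and
$\delta_1=\delta(\rho_1/\rho)^{3/2}$. Then
\[
\rho\le\rho_1\le u^{-2},\qquad\delta_1=u\rho_1,\qquad
\delta_1\rho_1^{-3}=\Lambda Q^{-2},\qquad\Lambda/R=u^3 .
\]
Cut $I_0$ into intervals of length $\asymp\rho_1$. Apply Theorem 1 with $d=3$ on
each of them and average over $z_0$. This replaces $(\rho,\delta)$ in
\eqref{second} by $(\rho_1,\delta_1)$. If
$\|\phi-\phi_1\|_{z,\rho_1}\ll\delta_1$, then \eqref{der} gives
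$q'/q-q_1'/q_1\ll Q^{-2}$. Distinct fractions $q'/q$ are $Q^{-2}$ apart, so each
function is close to members of only $O(1)$ leaves. By \eqref{split} we may treat
the leaves separately.

On a leaf use $\cE_3\le\cE_2$, and then Theorem 1 with $d=2$ on $I_0$. The integral
is $\lesssim u^{-1}\sum_{\text{leaves}}\cE_2(0;1/u,1)$. The conditions are now
$|\psi^{(i)}(0)|\le u^i$ for $i\le2$. By \eqref{leaf} they force $j\ll1$, and they
leave $O(u)$ choices of $v_0,v_1$. We obtain $\lesssim u^{-1}\cdot nu\cdot u^{1/2}$,
as required.

\emph{Case III.} Now $u=q=1$, $q'=0$, $n=R$, and there is one leaf. Also
\[
\delta/\rho=\mu^{-1/2},\qquad\Lambda/R=\mu^{-5/2},\qquad1\le\mu\le R^{1/7}.
\]
By Theorem 1 with $d=2$, the integral is $\lesssim\cE_2(0;1,\mu^{-1/2})$. By
\eqref{leaf} and Cauchy's inequality, it is enough to show that $O(R\mu)$ pairs
$p\asymp R$, $j\ll\mu^2$ satisfy
\[
\|f(p)\|\le\mu^{-1/2},\quad\|f'(p)\|\le\mu^{-1/2},\qquad
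f(x)=2\sqrt T\bigl(\sqrt{x+j}-\sqrt x\bigr)+\alpha_2j .
\]
The value $j=0$ gives $O(R)$ pairs. For $j\ne0$, Fej\'er's kernel bounds the number
of $p$ by
\[
\ll\frac1\mu\sum_{|m_1|,|m_2|\le\sqrt\mu}
\Bigl|\sum_{p\asymp R}e\bigl(m_1f(p)+m_2f'(p)\bigr)\Bigr| .
\]
Here $|f^{(i)}|\asymp|j|\mu^{-5/2}R^{2-i}$ for $i\ge1$. Apply Lemma 2 with the third
derivative if $m_1\ne0$, and with the second if $m_1=0\ne m_2$. In both cases
$R^{-19/14}\ll\lambda\ll R^{-1}$, so the inner sum is $O(R^{5/6})$. Each $j\ne0$
thus gives $O(R/\mu+R^{5/6})=O(R/\mu)$ values of $p$. This finishes the proof of
\eqref{second}.

\emph{Step 4: the first spacing problem.} For $\phi\in\cF$ and $z\in I_0$, let
$\mathcal B_\phi(z)$ be the box of vectors $\mathbf c=(c_0,c_1,c_2,c_3)$ with
$|c_j-\phi^{(j)}(z)|\le\frac12\delta\rho^{-j}$. Its volume is
\[
V=\delta^4\rho^{-6}=\Lambda^2/n .
\]
By \eqref{par}, \eqref{der} and the bound $u\le T^{1/20}$, in all three cases the
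box lies in the region
\begin{equation}\label{region}
-c_2\asymp\Lambda,\qquad c_3\ll\Lambda u^3/\mu .
\end{equation}
Throughout this region $b=-c_3/(3c_2)$ satisfies $b\ll u^2$.

In $\Sigma(s(z))$ substitute $h=qy+q'x$, $k=py+p'x$, and put $\xi=x-zy$. Since
$k-s(z)h=\pm\xi/(q+q'z)$, the amplitude becomes a weight in the variables
$\xi/(\rho Z)$, $y/Z$, supported where $\xi\ll\rho Z$ and $y\asymp Z$. Modulo $1$
the phase is
\[
\Theta=y\,\phi(z+\xi/y)-\frac{y^3}{24D^2\phi''(z+\xi/y)} .
\]
For $\mathbf c\in\mathcal B_\phi(z)$ we replace $\phi(z+t)$ by
$\phi_{\mathbf c}(t)=c_0+c_1t+c_2t^2/(2(1+bt))$, which satisfies
$\phi_{\mathbf c}^{(j)}(0)=c_j$ for $j\le3$. This turns $\Theta$ into
\[
\Theta_{\mathbf c}=c_0y+c_1\xi+\frac{c_2\xi^2}{2(y+b\xi)}
-\frac{(y+b\xi)^3}{24D^2c_2}.
\]
Let $\psi(t)=\phi(z+t)-\phi_{\mathbf c}(t)$, $t\ll\rho$. For $j\ge4$ we have
$\psi^{(j)}\ll\Lambda u^{2j-4}\le\delta\rho^{-j}$ by \eqref{par}. By Taylor's formula
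$\psi^{(j)}\ll\delta\rho^{-j}$ for all $j\ge0$. Moreover $Z\delta\le1$ and
$Z^3\delta\rho^{-2}\Lambda^{-2}=(Z\delta)^3\le1$. It follows that
$\Theta-\Theta_{\mathbf c}$ has bounded derivatives in $\xi/(\rho Z)$ and $y/Z$. So
$e(\Theta-\Theta_{\mathbf c})$ can be included in the weight.

Next we express $e(\Theta_{\mathbf c})$ through the integrals
\[
\cA_g(\xi,y)=\int g\Bigl(v+\frac y{2D}\Bigr)
\overline g\Bigl(v-\frac y{2D}\Bigr)e(-\xi v)\,dv
=\int\widehat g\Bigl(\eta+\frac\xi2\Bigr)
\overline{\widehat g}\Bigl(\eta-\frac\xi2\Bigr)e\Bigl(\frac{\eta y}D\Bigr)d\eta .
\]
Let $g_0(v)=\chi(v/W)e(-Dv^3/(6c_2))$, where the weight $\chi$ equals $1$ on a long
fixed interval about $0$. In the first integral for $\cA_{g_0}$ the phase is
\[
-\frac{yv^2}{2c_2}-\xi v-\frac{y^3}{24D^2c_2}.
\]
For $\xi\ll\rho Z$, $y\asymp Z$, the amplitude equals $1$ within distance $W$ of the
stationary point $-c_2\xi/y$, and $ZW^2/\Lambda=Y^{1/2}T^{-1/10}\ge T^{1/20}$. So the
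integral differs negligibly from the complete Fresnel integral.

Define $g_1$ by $\widehat g_1(\eta)=\widehat g_0(\eta)e(b\eta^2/(2D))$. The second
integral shows that $\cA_{g_1}(\xi,y)=\cA_{g_0}(\xi,y+b\xi)$. For $b\ne0$,
\[
|g_1(v)|=\sqrt{D/|b|}\;\Bigl|\int\chi(v'/W)\,
e\Bigl(-\frac{Dv'^3}{6c_2}-\frac{D(v-v')^2}{2b}\Bigr)dv'\Bigr| .
\]
As $b\rho=o(1)$, the second derivative of this phase has modulus $\asymp D/|b|$.
Hence $g_1\ll1$. For $|v|\ge CW$, repeated integration by parts gives
$g_1(v)\ll_j(|v|W/|b|)^{-j}$ for every $j$, and $W^2/|b|\gg T^{3/20}$. Cutting $g_1$
off smoothly, we obtain a function $g\ll1$, supported on $v\ll W$ and determined by
$c_2,c_3$, such that
\begin{equation}\label{amb}
\cA_g(\xi,y)\,e(c_0y+c_1\xi)
=e(\tfrac18)\sqrt{\frac{|c_2|}{y+b\xi}}\;e(\Theta_{\mathbf c})+\text{negligible}
\qquad(\xi\ll\rho Z,\ y\asymp Z).
\end{equation}

Take a weight $\kappa$ on $(0,\infty)$ that equals $1$ on our range of $y/Z$, and put
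\[
F(z,\mathbf c)=\sum_{x,y\in\mathbb Z}\kappa(y/Z)\,\cA_g(x-zy,y)\,
e\bigl(c_0y+c_1(x-zy)\bigr).
\]
By \eqref{amb}, $\Sigma(s(z))$ is $(Z/\Lambda)^{1/2}$ times this sum with one more
weight in $\xi/(\rho Z)$, $y/Z$, up to a negligible error. Fourier inversion of that
weight gives
\begin{equation}\label{point}
\Sigma(s(z))\ll(Z/\Lambda)^{1/2}F^*(z,\mathbf c)
\qquad(\mathbf c\in\mathcal B_\phi(z)),
\end{equation}
where
\[
F^*(z,\mathbf c)=1+\iint\Bigl|F\Bigl(z,c_0+\frac{a_0}Z,c_1+\frac{a_1}{\rho Z},
c_2,c_3\Bigr)\Bigr|\frac{da_0\,da_1}{(1+|a_0|+|a_1|)^3}.
\]
Poisson summation in $x$ shows that
\[
F=\sum_{y,j}\kappa\Bigl(\frac yZ\Bigr)g\Bigl(c_1+j+\frac y{2D}\Bigr)
\overline g\Bigl(c_1+j-\frac y{2D}\Bigr)e(c_0y+zyj).
\]
Put $m=2Dj+y$ and $l=2Dj-y$. Then $y=(m-l)/2$ and $yj=(m^2-l^2)/(8D)$. The only
condition on $m,l$ is $4D\mid m+l$, and we detect it by additive characters. Since
$F$ has period $1$ in $c_0$ and in $z$, Lemma 5 and Minkowski's inequality give
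\begin{equation}\label{first}
\int_{I_0}\int_0^1F^*(z,\mathbf c)^3\,dc_0\,dz\lesssim D^2ZW^2
\end{equation}
for all $c_1$ and all $c_2,c_3$ in \eqref{region}.

\emph{Step 5: conclusion.} Let $\Omega$ be the part of \eqref{region} with
$0\le c_0,c_1<1$. Let $m(z,\mathbf c)$ be the number of $\phi\in\cF$ with
$\mathbf c\in\mathcal B_\phi(z)$. The unit square is a fundamental domain for the
lattice of vectors $(v_0+v_1z,v_1)$. Hence, by \eqref{point},
\[
V\sum_{\phi\in\cF_0}|\Sigma(s(z))|\ll\Bigl(\frac Z\Lambda\Bigr)^{1/2}
\int_\Omega F^*m\,d\mathbf c,\qquad
\int_\Omega m^{3/2}d\mathbf c\le V\cE_3(z;\rho,\delta).
\]
Insert this in \eqref{target} and apply H\"older's inequality, \eqref{second} and
\eqref{first}:
\begin{align*}
\Sigma_u&\lesssim\frac{(Z/\Lambda)^{1/2}}{u\rho V}
\Bigl(\frac{\Lambda^2u^3}\mu D^2ZW^2\Bigr)^{1/3}\bigl(Vn\mu^{1/2}\bigr)^{2/3}\\
&=\frac n\rho\Bigl(\frac Z\Lambda\Bigr)^{1/2}(D^2ZW^2)^{1/3}
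=D^{2/3}T^{11/60}Y^{5/12}.
\end{align*}
There are $O(\ln T)$ values of $u$, and the assertion follows. \hfill$\square$

\sect{5. On mean values of $\boldsymbol{\zeta(s)}$ over short intervals}

Put $H=T^{3/10+\vep/2}$ and $\tau=T/(2\pi)$. Fix a weight $w\ge0$ with integral $1$
that is positive on $[0,1]$, and write
$\langle f\rangle=H^{-1}\int w((t-T)/H)f(t)\,dt$.

\hd{Theorem 3} \emph{Let $\frac12<\sigma\le\frac32$, and let $a,b$ be coprime
positive integers with $D=ab\le T^{\vep/20}$. Then, uniformly,
\[
\bigl\langle|\zeta(\sigma+it)|^2(a/b)^{it}\bigr\rangle
=\frac{\zeta(2\sigma)}{D^\sigma}+\tau^{1-2\sigma}\frac{\zeta(2-2\sigma)}{D^{1-\sigma}}
+O(T^{-\vep/20}).
\]}

\textsc{Proof.} Let $\alpha=\sigma-\frac12$ and $t=T+O(H)$. In the integral
\[
\frac1{2\pi i}\int_{(2)}\zeta(\sigma+s+it)\zeta(\sigma+s-it)\,\tau^se^{s^2}\frac{ds}s
\]
move the line to $\RRe(\sigma+s)=-\frac1{100}$. The poles other than $s=0$, and the
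range $|\IIm s|>\ln T$, contribute negligibly. On the rest of the new line the
functional equation produces the factor
$\tau^{1-2\sigma-2s}(1+O((1+|s|^2)H/T))$. After the substitution $s\to-s$ we find
\[
|\zeta(\sigma+it)|^2=\sum_{m,n}\frac{U(mn)}{\sqrt{mn}}\Bigl(\frac nm\Bigr)^{it}
+O(T^{-1/6}),\qquad
U(x)=\frac{x^{-\alpha}+\tau^{-2\alpha}x^\alpha}{2\pi i}
\int_{(2)}\Bigl(\frac\tau x\Bigr)^se^{s^2}\frac{ds}s .
\]
Here $x^jU^{(j)}(x)\ll_{j,C}(1+x/T)^{-C}$ for $x\gg1$.

The terms with $an=bm$ contribute
\[
\frac1{2\pi i}\int_{(2)}\Bigl(\frac{\zeta(2\sigma+2s)}{D^{\sigma+s}}
+\tau^{-2\alpha}\frac{\zeta(2-2\sigma+2s)}{D^{1-\sigma+s}}\Bigr)
\tau^se^{s^2}\frac{ds}s .
\]
Move the line to $\RRe s=-2$. The residues at $s=\pm\alpha$ cancel, the residue at
$s=0$ is the asserted main term, and the new integral is $O(T^{-1})$.

In the other terms put $h=an-bm$ and $x=(an+bm)/2$. By symmetry we may take $h>0$.
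For given $h$, the variable $x$ runs over a progression $h\varkappa+D\mathbb Z$, where
$2\varkappa$ is an integer depending only on $a,b$. Localize smoothly to $h\asymp A$,
$x\asymp P$. By the decay of $U$ and $\widehat w$ we may assume that
$P\lesssim\sqrt{DT}$ and $1\ll A\lesssim P/H$. Poisson summation in $x$ turns such a
piece into
\[
\frac1{P\sqrt D}\sum_{h,k}e\Bigl(-\frac{hk\varkappa}D\Bigr)
\int w_1\Bigl(\frac xP,\frac hA\Bigr)
e\Bigl(\tau\ln\frac{x+h/2}{x-h/2}+\frac{kx}D\Bigr)dx ,
\]
where $w_1$ is a weight. Apply Lemma 3 with $Z=\tau A/P\gg T^{1/3}$. Only
$k\asymp B=D\tau A/P^2$ contribute. With $v=\sqrt{hk/(D\tau)}\lesssim1/H$, the
critical value of the phase is
\[
\tau\Bigl(2\arsinh\frac v2+v\sqrt{1+v^2/4}\Bigr)
=2\tau v+\frac{\tau v^3}{12}+O(\tau v^5).
\]
The remainder and its derivatives in $h/A$, $k/B$ are $o(1)$, so it goes into the
weight. The first two terms are the non-linear part of the phase in Theorem 2, with
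$T_1=\tau/D$ in place of $T$. The factor $e(-hk\varkappa/D)$ has period $2D$ in $h$
and $k$. It is therefore a combination of characters $e(\alpha_1h+\alpha_2k)$ whose
coefficients have absolute sum at most $2D$.

For $Y=AB$ we have $Z=\sqrt{T_1Y}$ and $YT_1^{-2/5}\lesssim D^{7/5}T^{-\vep}$. So
Theorem 2 applies, and the piece is
\[
\lesssim D^{1/2}(T_1Y)^{-1/4}\cdot DT_1^{11/60}Y^{5/12}
=D^{3/2}\bigl(YT_1^{-2/5}\bigr)^{1/6}\lesssim T^{-\vep/15}.
\]
There are $O(\ln^2T)$ pieces. \hfill$\square$

\medskip
The following notation is kept to the end of the paper. Let $X=T^{\vep/400}$. Let
$\XX(p)$ be independent random variables, uniform on the unit circle and extended
multiplicatively to the positive rationals. Write $\EE$ for the expectation. A
\emph{polynomial of length $y$} is a sum $B(t)=\sum b_rr^{-it}$ over positive
rationals $r$ with numerator and denominator at most $y$. We use the same letter for
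the random variable $\sum b_r\XX(r)$. Note that $\sum|b_r|\le y(\EE|B|^2)^{1/2}$.

\hd{Definition 2} A \emph{tilt} is a random variable
$\exp\bigl(\RRe\sum_p\lambda_p\XX(p)p^{-1/2}\bigr)$, where the sum is finite and
$|\lambda_p|\le1$. A polynomial $B$ has \emph{mass at most} $\mathfrak m$ if $|B|^2$ is
everywhere majorized by a finite non-negative linear combination of tilts whose
expectation is at most $\mathfrak m$.

\medskip
A shift of $t$ does not change the mass. If a normalized tilt is used as a
probability density, the $\XX(p)$ remain independent, and each has density
$1+O(p^{-1/2})$. Fix a smooth function $g$ with values in $[0,1]$, equal to $1$ on
$(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Put
\[
\Psi(s)=\sum_n\mu(n)\,g\Bigl(\frac{\ln n}{\ln X}\Bigr)n^{-s},
\]
where $\mu$ is the M\"obius function.

\hd{Lemma 7} \emph{Let $B$ have length $X$ and mass at most $\mathfrak m$. Let
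$\sigma=\frac12+\alpha$ with $1/\ln T\le\alpha\le1$. Then for every interval
$I\subset[T/2,3T]$ with $|I|\ge H$,
\[
\frac1{|I|}\int_I|B(t)|^2\,|\zeta(\sigma+it)\Psi(\sigma+it)-1|^2dt
\ll\mathfrak mX^{-\alpha/2}.
\]}

\textsc{Proof.} By covering $I$, it suffices to bound the mean $\langle\cdot\rangle$.
The argument below is not affected if its center $T$ is changed by a bounded factor.
Put $\zeta(s,\XX)=\sum\XX(n)n^{-s}$, $\RRe s>\frac12$, and expand the square.

The first main term of Theorem 3 gives $\EE|\zeta(\sigma,\XX)\Psi B|^2$. The second
main term is $O(T^{-1/4})$ if $\sigma\ge\frac34$. If $\sigma<\frac34$, its total
contribution is not positive. Indeed, $\zeta(2-2\sigma)<0$, and
$a/b\mapsto(ab)^{\sigma-1}$ is a positive definite function on the positive
rationals, being a product of Fourier coefficients of Poisson kernels. For the cross
terms we use $\zeta(\sigma+it)=\sum_{n\le T}n^{-\sigma-it}+O(T^{-1/2})$ and the decay
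of $\widehat w$. They show that
$\langle\zeta(\sigma+it)r^{-it}\rangle=\EE\,\zeta(\sigma,\XX)\XX(r)+O(T^{-1/2})$ for
every $r$ that occurs. Since $T^{\vep/20}=X^{20}$, we obtain
\[
\bigl\langle|B|^2|\zeta\Psi-1|^2\bigr\rangle
\le\EE|B|^2|\zeta(\sigma,\XX)\Psi-1|^2+O(\mathfrak mX^{-1}).
\]
It remains to prove that $\EE'|\zeta(\sigma,\XX)\Psi-1|^2\ll X^{-\alpha/2}$, where
$\EE'$ is the expectation under any normalized tilt.

Let $\widetilde g(\xi)=-\int g'(v)e^{\xi v}dv$. On every line $\RRe\xi<0$ we have
$g(v)-1=\frac1{2\pi i}\int\widetilde g(\xi)e^{-\xi v}\,d\xi/\xi$. Comparing the
coefficients of $\XX(n)$, we see that
\[
\zeta(\sigma,\XX)\Psi-1=\frac1{2\pi i}\int_{\RRe\xi=-\frac12\alpha\ln X}
\frac{\zeta(\sigma,\XX)}{\zeta(\sigma+\xi/\ln X,\XX)}\,\widetilde g(\xi)\frac{d\xi}\xi .
\]
On this line $|\xi|\gg1$ and $\widetilde g(\xi)\ll_jX^{-\alpha/4}|\xi|^{-j}$. The Euler
factor of the quotient is $1+d_p\XX(p)/(1-p^{-\sigma}\XX(p))$, where
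\[
d_p=p^{-\sigma}-p^{-\sigma-\xi/\ln X}
\ll p^{-1/2-\alpha/2}\min\bigl(1,|\xi|\ln p/\ln X\bigr).
\]
Its mean square under $\EE'$ is $1+O(|d_p|p^{-1/2})$, and
$\sum_p|d_p|p^{-1/2}\ll\ln(2+|\xi|)$. So the quotient has $L^2$-norm at most
$(2+|\xi|)^{O(1)}$. Minkowski's inequality gives the required bound.
\hfill$\square$

\sect{6. On the moments of $\boldsymbol{S(t)}$ and $\boldsymbol{\Delta_n}$}

Let $N^{3/10+\vep}\le M\le N$ and $T=t_N$. Then $[t_N,t_{N+M}]$ has length at least
$H$ and lies in $[T,\frac52T]$. Consider the mean
\[
\AV f=\frac1{\pi M}\int_{t_N}^{t_{N+M}}f(t)\,d\vartheta(t).
\]
Since $\vartheta'$ is monotonic and $O(\ln T)$, we have
$\AV r^{it}\ll\ln T/(M|\ln r|)$ for $r\ne1$. Hence polynomials of length $X^2$ satisfy
\begin{equation}\label{transfer}
\AV B_1B_2=\EE B_1B_2+O\bigl(T^{-1/5}(\EE|B_1|^2\,\EE|B_2|^2)^{1/2}\bigr).
\end{equation}
Put $x=X^{1/4}$ and $x_j=x^{8^{-j}}$, and let $J$ be the least index with $x_J<8$. Let
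$V_J=0$, and for $0\le j<J$ put
\[
V_j(t)=\frac1\pi\IIm\sum_{p<x_j}p^{-1/2-it},\qquad U_j=V_j-V_{j+1}.
\]
Let $\mathcal D_j$ be the set of $t$ for which $|S-V_j|>C_08^j$ or $|U_j|>4^j$, where
$C_0$ is a large constant.

\hd{Lemma 8} \emph{If $B$ has length $X$ and mass at most $\mathfrak m$, then
$\AV(|B|^2\mathbf 1_{\mathcal D_j})\ll\mathfrak m\exp(-8^j)$ for $0\le j<J$.}

\hd{Proof} Put $y=x_j^{1/3}\ge2$. Suppose first that $t$ violates the hypothesis of
Lemma 1. The subharmonic function $|\zeta\Psi-1|^2$ equals $1$ at the zero in
question. Averaging over the disc of radius $1/\ln y$ about this zero, we get
\[
1\le(\ln y)^2\int_{1/\ln y}^1\int_{|v|\le30y^{3\alpha}/\ln y}
\bigl|(\zeta\Psi-1)(\tfrac12+\alpha+it+iv)\bigr|^2dv\,d\alpha .
\]
Apply Lemma 7 to the shifts of $B$. Since $y^3\le X^{1/4}$, such $t$ contribute
\[
\ll\mathfrak m\ln y\int_{1/\ln y}^1X^{-\alpha/4}d\alpha
\ll\mathfrak m\exp(-3\cdot8^j).
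\]

For the remaining $t$, Lemma 1 gives $S-V_j\ll8^j+|Y_1|+|Y_2|$. Also $U_j=\IIm Y_3$.
Here each $Y_i$ has the form
\[
Y=\sum_{p<x_j}\bigl(a_pp^{-1/2-it}+b_pp^{-1-2it}\bigr),\qquad
a_p\ll\frac{\ln p}{\ln x_j},\quad b_p\ll1 .
\]
If $C_0$ is large and $t\in\mathcal D_j$, then $|Y_i|>4^j$ for some $i$. Under a
normalized tilt, $Y$ has mean $O(1)$ and is a sum of independent terms whose squared
maxima have sum $O(1)$. Hoeffding's inequality gives $\EE'|Y|^{2l}\le(Cl)^l$. Take
$l=8^j$. Then $BY^l$ has length $Xx^2\le X^2$. By \eqref{transfer}, the set where
$|Y|>4^j$ contributes
\[
\ll16^{-jl}\,\EE|BY^l|^2\le\mathfrak m(C2^{-j})^l\ll\mathfrak me^{-l}.
\eqno\square
\]

\hd{Theorem 4} \emph{Put $G(z)=\exp(z^2L/(4\pi^2))$. There is $c_0=c_0(\vep)>0$ such
that, for all complex $z$ with $|\RRe z|\le c_0$,
\[
\AV e^{zS(t)}=G(z)+O\bigl(|z|\,G(\RRe z)\bigr).
\]}

\textsc{Proof.} Let $u=\RRe z$. We may assume that $L^{-1/2}\le|z|\le c_0$. Indeed,
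smaller $z$ are then covered by Schwarz's lemma, and larger $z$ by the bound
$|\AV e^{zS}|\le\AV e^{uS}\ll G(u)$.

Let $e_k$ be the Taylor polynomial of the exponential of degree $k$. For real $U$,
\begin{equation}\label{taylor}
|e_k(zU/2)^2-e^{zU}|\le2|2z|^{k+1}e^{|U|/2},\qquad
|e_k(zU/2)-1|\le|2z|e^{|U|/4}.
\end{equation}
Define
\[
B_j=\prod_{j\le i<J}e_{4^i}(zU_i/2)\quad(j\le J),\qquad
B_j'=(B_j-B_{j+1})/z\quad(j<J).
\]
These polynomials have length $\prod x_i^{4^i}\le x^2\le X$. The random variables $U_i$
are independent, $\EE e^{|U_i|/2}\ll1$ and $\EE e^{uU_i}\ge1$. Since
$\sum_{p<x}1/p=L+O(1)$,
\[
\EE e^{zV_0}=\prod_{p<x}\Bigl(1+\frac{z^2}{4\pi^2p}
+O\Bigl(\frac{|z|^4}{p^2}\Bigr)\Bigr)=G(z)\bigl(1+O(|z|^2)\bigr).
\]
Use \eqref{taylor} and $e^{|U|/2}\le e^{U/2}+e^{-U/2}$ in each factor. We see that all
$B_j$ and $B_j'$ have mass $O(G(u))$, and that
$\EE B_0^2=\EE e^{zV_0}+O(|z|^2G(u))$. By \eqref{transfer},
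\begin{equation}\label{main}
\AV B_0^2=G(z)+O(|z|G(u)).
\end{equation}

Let $j(t)$ be the least $j$, $0\le j\le J$, such that $t\notin\mathcal D_i$ for all
$j\le i<J$. Suppose that $j(t)=j$. Then $S-V_j\ll8^j$; for $j=J$ this follows from
\eqref{RvM}. Also $|U_i|\le4^i$ for $i\ge j$, so \eqref{taylor} gives
$B_j^2=e^{zV_j}(1+O(|z|^2))$. Writing $B_j^2-B_0^2$ as a telescoping sum, we obtain
\[
e^{zS}-B_0^2\ll|z|\,8^je^{C|z|8^j}|B_j|^2
+|z|\sum_{i<j}\bigl(|B_i'|^2+|B_i|^2+|B_{i+1}|^2\bigr).
\]
If $j\ge1$, then $t\in\mathcal D_{j-1}$. By Lemma 8, and by \eqref{transfer} for $j=0$,
\[
\AV|e^{zS}-B_0^2|\ll|z|G(u)\sum_{j\ge0}8^j\exp\bigl(Cc_08^j-8^{j-1}\bigr)\ll|z|G(u),
\]
provided that $c_0$ is small. Together with \eqref{main} this gives the assertion.
\hfill$\square$

\medskip
We come to the main result. Put
\[
\mu_a=\frac1{\sqrt\pi}\,\Gamma\Bigl(\frac{a+1}2\Bigr)\Bigl(\frac L{\pi^2}\Bigr)^{a/2},
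\qquad\text{so that}\qquad\mu_{2k}=\frac{(2k)!}{k!}\frac{L^k}{(2\pi)^{2k}} .
\]

\hd{Theorem 5} \emph{There is $c=c(\vep)>0$ with the following property. Let
$N\ge N_0(\vep)$ and $N^{3/10+\vep}\le M\le N$. Then for either sign and all real $a$
with $2\le a\le2cL$,
\begin{equation}\label{onesided}
\sum_{N<n\le N+M}(\pm\Delta_n)_+^a
=\frac{M\mu_a}2\Bigl(1+O\Bigl(\sqrt{a/L}\Bigr)\Bigr).
\end{equation}
Formulas \eqref{even} and \eqref{odd} hold for all integers $1\le k\le cL$. The implied
constants depend only on $\vep$.}

\hd{Proof} We first pass from $\Delta_n$ to $S(t_n+0)$, as in \cite[Lemma 2]{K1}. By
\eqref{RvM}, for an integer $j$,
\[
-\Delta_n\ge j\iff\gamma_n\le t_{n-j}\iff S(t_{n-j}+0)\ge j .
\]
Both $-\Delta_n$ and $S(t_n+0)$ are integers of size $O(\ln N)$. So the numbers of
times that they take a given value for $N<n\le N+M$ differ by $O(\ln N)$. Replacing
one by the other changes our sums by at most $(C\ln N)^{a+2}=N^{o(1)}$, which is
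admissible.

Next, $N(t)$ does not decrease. Hence $S(t_n+0)\ge S(t)-1$ on $(t_{n-1},t_n)$, and
$S(t_n+0)\le S(t)+1$ on $(t_n,t_{n+1})$. For each of the non-decreasing functions
$f(y)=y_+^a$, $-(-y)_+^a$ and $y$, this gives
\begin{equation}\label{sandwich}
M\AV f(S-1)\le\sum_{N<n\le N+M}f(S(t_n+0))\le M\AV f(S+1)+N^{o(1)}.
\end{equation}

Let $Y=\pm S\pm1$, with any choice of signs. By Theorem 4,
$\AV e^{zY}=G(z)+O(|z|G(u))$ for $\RRe z=u\in(0,c_0]$. Put $v=L/(2\pi^2)$ and
$u=\sqrt{a/v}$; then $u\le c_0$ if $c$ is small. We have
\[
\AV Y_+^a=\frac{\Gamma(a+1)}{2\pi i}\int_{(u)}\AV e^{zY}\frac{dz}{z^{a+1}} .
\]
Since $G$ is the Laplace transform of the normal law with variance $v$, the term $G(z)$
contributes exactly $\mu_a/2$. By Stirling's formula the error is
\[
\ll\Gamma(a+1)e^{a/2}\int_{(u)}\frac{|dz|}{|z|^a}
\ll\Gamma(a+1)e^{a/2}u^{1-a}a^{-1/2}\ll u(av/e)^{a/2}\ll\mu_a\sqrt{a/L}.
\]
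With \eqref{sandwich} this proves \eqref{onesided}.

Adding the two formulas \eqref{onesided} with $a=2k$ gives \eqref{even}. Subtracting
them with $a=2k-1\ge3$ gives \eqref{odd}, because
$\mu_{2k-1}\sqrt{k/L}\asymp\mu_{2k}/L$. Finally, Theorem 4 and Cauchy's formula on the
circle $|z|=L^{-1/2}$ give $\AV S\ll1$. So \eqref{sandwich} with $f(y)=y$ gives
\eqref{odd} for $k=1$. \hfill$\square$

\end{document}
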